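\documentclass[11pt, a4paper]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin = 2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\lk}{lk}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Graphs with no induced $K_{2,2}$ and the Nevo--Peeva conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a non-complete graph with no induced $K_{2,2}$ and let $I$ be the monomial ideal generated by its missing edges (so $I$ is the edge ideal of a gap-free graph). Which powers of $I$ have a linear resolution? Nevo and Peeva conjectured that all large powers do. We prove this by showing that $\reg I^s = \max\{2s, \reg I + s - 1\}$ for every $s \ge 1$ and over every field.

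We also show that $\reg I = O(\log\log n)$, where $n$ is the number of vertices, so the powers are linear from $s = O(\log\log n)$ onwards. This improves a logarithmic bound of Dao, Huneke and Schweig. Our arguments involve collections of disjoint missing edges, which Holmsen and Illingworth used to find large cliques.
\end{abstract}

\section{Introduction}

Fix a field $\Bbbk$ and a non-complete graph $G$ on a set $V$ of $n$ vertices. The missing edges of $G$ generate an ideal
\[
I_G = (x_u x_v : u \ne v,\ uv \notin E(G)) \subset S = \Bbbk[x_v : v \in V],
\]
which is the edge ideal of the complement of $G$. The regularity $\reg I$ of a homogeneous ideal is the largest value of $j - i$ for which the graded Betti number $\beta_{i,j}(I)$ is non-zero. The power $I_G^s$ is generated in degree $2s$, so $\reg I_G^s \ge 2s$, with equality exactly when $I_G^s$ has a linear resolution. For which $G$ and $s$ does this happen? The case $s = 1$ is classical.

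\begin{proposition}[Fr\"oberg,~\cite{Froberg}; Herzog-Hibi-Zheng,~\cite{HHZ}]\label{chordal}
The ideal $I_G$ has a linear resolution if and only if $G$ is chordal. In that case every power of $I_G$ has a linear resolution.
\end{proposition}

\noindent Francisco, H\`a and Van Tuyl (see~\cite{NP}) observed that if any power of $I_G$ has a linear resolution, then $G$ has no induced $K_{2,2}$. The complement of such a graph is called \emph{gap-free}. Nevo and Peeva showed that this condition does not force $I_G^2$ to have a linear resolution, and proposed that it suffices for large powers.

\begin{conjecture}[Nevo-Peeva,~\cite{NP}]\label{NPconj}
If $G$ has no induced $K_{2,2}$, then $I_G^s$ has a linear resolution for all sufficiently large $s$.
\end{conjecture}

\noindent They also asked whether $s \ge 2$ is enough when $\reg I_G \le 3$. Following work of Nevo~\cite{Nevo} on the second power, Conjecture~\ref{NPconj} was proved when the complement of $G$ has no induced cricket (Banerjee~\cite{Banerjee}), no induced diamond or no induced four-cycle (Erey~\cite{Erey1, Erey2}). The closest result we know of which forbids no further subgraph concerns the second and third powers.

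\begin{proposition}[Minh-Vu,~\cite{MV}]\label{MVprop}
If $G$ has no induced $K_{2,2}$ and $s \in \{2, 3\}$, then $\reg I_G^s = \max\{2s, \reg I_G + s - 1\}$.
\end{proposition}

\noindent We show that this formula holds for all powers.

\begin{theorem}\label{powers}
Let $G$ be a non-complete graph with no induced $K_{2,2}$. For every positive integer $s$,
\[
\reg I_G^s = \max\{2s,\ \reg I_G + s - 1\}.
\]
In particular, $I_G^s$ has a linear resolution if and only if $s \ge \reg I_G - 1$.
\end{theorem}

\noindent This proves Conjecture~\ref{NPconj} and gives a positive answer to the question about $\reg I_G \le 3$.

How large can the threshold $\reg I_G - 1$ be? Dao, Huneke and Schweig~\cite{DHS} proved that it is $O(\log n)$. Constantinescu, Kahle and Varbaro~\cite{CKV} showed that it is unbounded, and that it is $O(\log\log n)$ when $S/I_G$ is Cohen--Macaulay. We remove the Cohen--Macaulay hypothesis and replace $n$ by the independence number $\alpha(G)$. All logarithms are natural.

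\begin{theorem}\label{loglog}
Let $G$ be a non-complete graph with no induced $K_{2,2}$ and with $\alpha(G) \le m$, where $m \ge 3$. Then
\[
\reg I_G \le 14 \log\log m + 40.
\]
In particular, if $n \ge 3$ then $I_G^s$ has a linear resolution for all $s \ge 14 \log\log n + 39$.
\end{theorem}

\noindent The proofs share some elementary ingredients with Illingworth's work on cliques in graphs with no induced $K_{2,t}$~\cite{Illingworth}, which builds on that of Holmsen~\cite{Holmsen}. For $t = 2$ their argument takes a maximal collection of disjoint missing edges, notes that any two are joined by a further missing edge, and then finds a clique in the common neighbourhood of a missing edge. Now a monomial lies in $I_G^s$ exactly when its multiset of variables contains $s$ disjoint missing edges. We use the same two properties of missing edges, (A) and (B) below, in showing that the only obstructions to this are cliques, and that the best obstructions are arranged in a tree.

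\section{Notation, main result and organisation}

We write $\Gamma(v)$ for the neighbourhood of $v$ and $G_v$ for $G[\Gamma(v)]$. A \emph{missing edge} is a pair of distinct non-adjacent vertices. Each of the following says that $G$ has no induced $K_{2,2}$.
\begin{itemize}
\item[(A)] Any two disjoint missing edges are joined by a third missing edge.
\item[(B)] The common neighbourhood of the two ends of a missing edge is a clique.
\end{itemize}

The empty set counts as a clique. A clique $K$ splits $V$ into three parts: $K$ itself, the set $\Gamma(K)$ of vertices outside $K$ adjacent to all of $K$, and the set $M(K)$ of vertices with a missing edge to $K$. Let $y_K$ be the function taking the values $0$, $1$ and $2$ on these parts respectively. Then
\begin{equation}\label{cover}
y_K(u) + y_K(v) \ge 2 \quad \text{for every missing edge } uv.
\end{equation}
A \emph{weighting} is a vector $a \in \mathbb{Z}_{\ge 0}^V$. We put $a(U) = \sum_{v \in U} a_v$, $|a| = a(V)$ and $x^a = \prod_v x_v^{a_v}$.

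\begin{definition}
Given a weighting $a$, the cost of a clique $K$ is
\[
c(K) = c_a(K) = \sum_{v \in V} a_v y_K(v) = |a| - a(K) + a(M(K)).
\]
For an integer $s$, let $\Delta(G, a, s)$ be the simplicial complex consisting of all subsets of cliques of cost less than $2s$.
\end{definition}

\noindent It will be convenient to grade homology by the sizes of faces. If $\cL = \Delta \setminus \Delta'$ for simplicial complexes $\Delta' \subset \Delta$, then $C(\cL)$ is the relative chain complex over $\Bbbk$ with basis $\cL$, in which a face $F$ (possibly $F = \emptyset$) has degree $|F|$. Its homology is denoted $\cH_i(\cL)$. Thus $\cH_i(\Delta)$ is the usual reduced homology $\widetilde{H}_{i-1}(\Delta; \Bbbk)$. A complex with no faces at all, such as $\Delta(G, a, s)$ for $s \le 0$, has no homology. The link of a set $B$ is $\lk_\Delta B = \{F \subset V \setminus B : F \cup B \in \Delta\}$. Writing $\Delta - v$ for the faces which avoid $v$, there is an exact sequence
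\begin{equation}\label{les}
\cH_i(\Delta - v) \longrightarrow \cH_i(\Delta) \longrightarrow \cH_{i-1}(\lk_\Delta \{v\}).
\end{equation}

Theorem~\ref{powers} will be deduced from the following vanishing statement, which is our main result.

\begin{theorem}\label{main}
Let $G$ be a graph with no induced $K_{2,2}$, let $a$ be a weighting and let $s \le |a|$ be an integer. If $\cH_i(\Delta(G, a, s)) \ne 0$, then $|a| + i \le 2s - 1$.
\end{theorem}

\noindent The connection with ideals is through the \emph{degree complex} of a monomial ideal $I$,
\[
\Delta_a(I) = \bigl\{F \subset V : x^a \notin I \cdot S[x_v^{-1} : v \in F]\bigr\}.
\]
The first assertion of the next lemma amounts to the normality of $I_G$, which follows from known criteria~\cite{OH, SVV}. We include the short proof.

\begin{lemma}\label{matching}
Let $G$ have no induced $K_{2,2}$ and let $s \ge 1$. Then $x^a \in I_G^s$ if and only if $c_a(K) \ge 2s$ for every clique $K$. Furthermore $\Delta_a(I_G^s) = \Delta(G, a, s)$.
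\end{lemma}

\begin{proof}
If $x^a \in I_G^s$, then every clique has cost at least $2s$ by \eqref{cover}. Suppose that $x^a \notin I_G^s$. Form a graph $H$ with $a_v$ copies of each vertex $v$, joining copies of $u$ and $v$ whenever $uv$ is a missing edge of $G$. A largest collection of disjoint edges of $H$ has size $\nu \le s - 1$. By the Tutte--Berge formula (see~\cite{LP}) there is a set $U \subset V(H)$ with $\nu = |U| + \sum_C \lfloor |C|/2 \rfloor$, where the sum is over the components $C$ of $H - U$.

Any two disjoint edges of $H$ are joined by a third. This is (A) if the underlying missing edges are disjoint, and is clear otherwise. So $H - U$ consists of a set $Z$ of isolated vertices and at most one other component $C$ (put $C = \emptyset$ if there is none). Let $K$ be the set of vertices of $G$ with a copy in $Z$. Then $K$ is a clique, $a(K) \ge |Z|$, and every copy of every vertex of $M(K)$ lies in $U$. Hence
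\[
c_a(K) \le |a| - |Z| + |U| = 2|U| + |C| \le 2\nu + 1 < 2s.
\]

Finally, $F \in \Delta_a(I_G^s)$ exactly when $x^a$ stays outside $I_G^s$ however much we increase the weights on $F$. Doing so leaves the cost of $K$ unchanged if $F \subset K$, and makes it arbitrarily large otherwise. This gives the second assertion.
\end{proof}

\noindent We also need to describe links. Let $B$ be a clique with $a(B) = 0$, let $p = a(M(B))$ and let $a'$ be the restriction of $a$ to $\Gamma(B)$. The cliques containing $B$ are the sets $B \cup K$ with $K$ a clique of $G[\Gamma(B)]$, and $c_a(B \cup K) = 2p + c_{a'}(K)$. Therefore
\begin{equation}\label{link}
\lk_{\Delta(G,a,s)} B = \Delta(G[\Gamma(B)], a', s - p) \quad \text{and} \quad |a'| = |a| - p.
\end{equation}

In Section~\ref{secpowers} we derive Theorem~\ref{powers} from Theorem~\ref{main}. Section~\ref{seccliques} describes the cheapest cliques containing a given face, and Section~\ref{secproof} uses this description to prove Theorem~\ref{main}. The bound on $\reg I_G$ in Theorem~\ref{loglog} is proved in Section~\ref{secloglog} and does not depend on Theorem~\ref{main}.

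\section{Regularity of powers for graphs with no induced $K_{2,2}$}\label{secpowers}

We recall two standard formulae. The first is Takayama's description of local cohomology, in the form given in~\cite{MNPTV}. It is also the basis of the proof of Proposition~\ref{MVprop}. Recall that $\reg I = \reg(S/I) + 1$ for a non-zero proper homogeneous ideal $I$.

\begin{proposition}[Takayama,~\cite{Takayama}]\label{takayama}
For a proper monomial ideal $I$, $\reg(S/I)$ is the largest value of $|a| + i$ over all weightings $a$, sets $B \subset V$ with $a(B) = 0$ and integers $i$ such that $\cH_i(\lk_{\Delta_a(I)} B) \ne 0$.
\end{proposition}

\noindent Let $X(G)$ be the complex of all cliques of $G$ and put $\rho(G) = \reg(S/I_G)$.

\begin{proposition}[Hochster, see~\cite{MS}]\label{hochster}
$\rho(G)$ is the largest $i$ such that $\cH_i(\lk_{X(G)} B) \ne 0$ for some clique $B$. It is also the largest $i$ such that $\cH_i(X(G[W])) \ne 0$ for some $W \subset V$.
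\end{proposition}

\begin{proof}[Proof of Theorem~\ref{powers}]
Write $\rho = \rho(G)$. We must show that $\reg(S/I_G^s) = \max\{2s - 1, \rho + s - 1\}$. By Lemma~\ref{matching}, the degree complexes of $I_G^s$ are the complexes $\Delta(G, a, s)$. Every clique has cost at most $2|a|$, so
\begin{equation}\label{light}
\Delta(G, a, s) = X(G) \quad \text{whenever } |a| \le s - 1.
\end{equation}

For the upper bound, take $a$, $B$ and $i$ as in Proposition~\ref{takayama}. The link of $B$ has a face, so $B$ is a clique. If $|a| \le s - 1$, then $i \le \rho$ by \eqref{light} and Proposition~\ref{hochster}, and so $|a| + i \le \rho + s - 1$. If $|a| \ge s$, then Theorem~\ref{main} applies to the complex in \eqref{link}. It gives $|a| - p + i \le 2(s - p) - 1$, and so $|a| + i \le 2s - 1$.

For the lower bound, $\reg(S/I_G^s) \ge 2s - 1$ because $I_G^s$ is generated in degree $2s$. Choose a clique $B$ with $\cH_\rho(\lk_{X(G)} B) \ne 0$. As $G$ is not complete, there is a vertex outside $B$. Give it weight $s - 1$ and give all other vertices weight zero. Then \eqref{light} and Proposition~\ref{takayama} show that $\reg(S/I_G^s) \ge s - 1 + \rho$.
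\end{proof}

\section{Cliques of least cost}\label{seccliques}

Throughout this section $G$ has no induced $K_{2,2}$ and \emph{every weight $a_v$ is positive}. For a clique $F$, let $\varphi(F)$ be the least cost of a clique containing $F$, and let $\cO(F)$ be the set of cliques which contain $F$ and have cost $\varphi(F)$. The function $\varphi$ does not decrease when $F$ is enlarged. So, for an integer $t$ and a clique $K$, each of
\[
\cL_t = \{F : \varphi(F) = t\} \quad \text{and} \quad \cL(K) = \{F \subset K : \varphi(F) = c(K)\}
\]
is a difference of two simplicial complexes. We will bound the homology of each $\cL(K)$ and then see how these pieces fit together to form $\cL_t$.

We begin with an uncrossing inequality, of the kind familiar from the theory of half-integral vertex covers~\cite{NT}. For cliques $K$ and $L$ define
\[
K \vee L = \{v : y_K(v) + y_L(v) \le 1\}.
\]
Note that $K \cap L \subset K \vee L \subset K \cup L$, and that $K \vee L = K \cup L$ if $K \cup L$ is a clique.

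\begin{lemma}\label{uncross}
The sets $K \vee L$ and $K \cup (K \vee L)$ are cliques and, at every vertex,
\begin{equation}\label{pointwise}
y_{K \cap L} + y_{K \vee L} \le y_K + y_L.
\end{equation}
If $K, L \in \cO(F)$, then $K \cap L$ and $K \vee L$ are in $\cO(F)$ and equality holds in \eqref{pointwise} at every vertex.
\end{lemma}

\begin{proof}
Let $\sigma = y_K + y_L$, so $K \cap L$ is the set on which $\sigma = 0$. By \eqref{cover}, $\sigma(u) + \sigma(v) \ge 4$ for every missing edge $uv$. Hence $K \vee L$ is a clique. It is disjoint from $M(K)$, so its union with $K$ is a clique too.

A vertex with $\sigma \le 3$ has no missing edge to $K \cap L$, and a vertex with $\sigma \le 2$ has none to $K \vee L$. So, for $\sigma = 0, 1, 2, 3, 4$, the left-hand side of \eqref{pointwise} is at most $0 + 0$, $1 + 0$, $1 + 1$, $1 + 2$, $2 + 2$ respectively.

If $K, L \in \cO(F)$, then $K \cap L$ and $K \vee L$ contain $F$, so each has cost at least $\varphi(F)$. By \eqref{pointwise} their costs sum to at most $2\varphi(F)$. Thus both are in $\cO(F)$ and, as the weights are positive, \eqref{pointwise} is an equality.
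\end{proof}

\noindent In particular, $\cO(F)$ is closed under intersections and under those unions which are cliques. To deal with a single piece $\cL(K)$ we use the following theorem.

\begin{proposition}[Conca-Herzog,~\cite{CH}]\label{concaherzog}
In a polynomial ring over a field, a product of $d \ge 1$ non-zero ideals, each generated by linear forms, has regularity $d$.
\end{proposition}

\begin{lemma}\label{piece}
If $K$ is a clique and $\cH_i(\cL(K)) \ne 0$, then $|a| + i \le c(K)$.
\end{lemma}

\begin{proof}
If $K = \emptyset$, then $i = 0$ and $c(K) = |a|$, so assume $K \ne \emptyset$. Since $\cL(K)$ is non-empty, no clique containing $K$ is cheaper than $K$. Let $\Sigma$ be the complex of subsets of $K$ which are not in $\cL(K)$, that is, which lie in a clique cheaper than $K$. The full simplex on $K$ has no homology, so $\cH_{i-1}(\Sigma) \cong \cH_i(\cL(K)) \ne 0$.

We first show that each $F \in \Sigma$ lies in a \emph{subset} of $K$ which is cheaper than $K$. Take a clique $L \supset F$ with $c(L) < c(K)$ and let $J = K \vee L$. By Lemma~\ref{uncross}, $K \cup J$ is a clique and
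\[
c(K \cap L) + c(J) \le c(K) + c(L), \qquad c(K \cap J) + c(K \cup J) \le c(K) + c(J).
\]
Adding these and using $c(K \cup J) \ge c(K)$ gives $c(K \cap L) + c(K \cap J) < 2c(K)$. Both $K \cap L$ and $K \cap J$ contain $F$, so one of them is as required.

For $w \in M(K)$, let $D_w \ne \emptyset$ be the set of non-neighbours of $w$ in $K$. For $Y \subset K$ we have
\[
c(K \setminus Y) - c(K) = a(Y) - a(\{w \in M(K) : D_w \subset Y\}).
\]
Thus a set $F \subset K$ is in $\Sigma$ if and only if the right-hand side is negative for some $Y \subset K \setminus F$. Take $a_w$ tokens for each $w \in M(K)$. By Hall's theorem, $F \notin \Sigma$ if and only if the tokens can be placed so that those of each $w$ lie in $D_w$ and each $v \in K \setminus F$ receives at most $a_v$ tokens (there is no limit on $F$). This says precisely that $\Sigma$ is the degree complex $\Delta_{a|_K}(T)$ of the ideal
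\[
T = \prod_{w \in M(K)} (x_v : v \in D_w)^{a_w} \subset \Bbbk[x_v : v \in K].
\]
As $\Sigma$ has a face, $M(K) \ne \emptyset$, and so $\reg T = a(M(K))$ by Proposition~\ref{concaherzog}. Proposition~\ref{takayama}, with $B = \emptyset$, now gives $a(K) + i - 1 \le a(M(K)) - 1$. This rearranges to $|a| + i \le c(K)$.
\end{proof}

\noindent Now define a graph $\cT_t$. Its vertices are the cliques of cost $t$ for which every strictly larger clique has cost greater than $t$. Two of them, $K$ and $L$, are adjacent if no third vertex of $\cT_t$ contains $K \cap L$. For $F \in \cL_t$, let $\cT_t(F)$ be the subgraph induced on the vertices which contain $F$. These vertices are exactly the maximal members of $\cO(F)$.

\begin{lemma}\label{tree}
For every $F \in \cL_t$, the graph $\cT_t(F)$ is a tree. If $t$ is odd, it has just one vertex.
\end{lemma}

\begin{proof}
There is at least one vertex, and we may assume that there are at least two. Let $K$ and $L$ be any two distinct vertices. By Lemma~\ref{uncross}, $K \cup (K \vee L) \in \cO(F)$, so $K \vee L \subset K$ by maximality. Similarly $K \vee L \subset L$. Hence $K \vee L = K \cap L$, and equality in \eqref{pointwise} reads
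\begin{equation}\label{midpoint}
y_K + y_L = 2 y_{K \cap L}.
\end{equation}
By maximality again, $K \cup L$ is not a clique, so there is a missing edge $uv$ with $u \in K$ and $v \in L$. Considering parity in \eqref{midpoint} shows that $\Gamma(K) = \Gamma(L)$. This set lies in the common neighbourhood of $u$ and $v$, so it is a clique by (B). Then $K \cup \Gamma(K)$ is a clique of cost $t - a(\Gamma(K))$, which forces $\Gamma(K) = \emptyset$.

Thus every vertex $K$ of $\cT_t(F)$ is a maximal clique of $G$, and $t = 2a(M(K))$ is even. Furthermore, by \eqref{midpoint},
\begin{equation}\label{outside}
\text{every vertex of $G$ outside $K \cup L$ has a missing edge to $K \cap L$.}
\end{equation}
Note that \eqref{outside} also holds when $K = L$.

If distinct $K$ and $L$ are not adjacent, then a third vertex $J$ of $\cT_t(F)$ contains $K \cap L$, and $J \subset K \cup L$ by \eqref{outside}. The symmetric differences $K \triangle J$ and $J \triangle L$ are then both smaller than $K \triangle L$. By induction, $\cT_t(F)$ is connected.

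For vertices $J, K, L$ of $\cT_t(F)$, consider their median
\[
\mu(J, K, L) = (J \cap K) \cup (J \cap L) \cup (K \cap L).
\]
Any two of its elements lie together in one of $J, K, L$, so it is a clique and hence belongs to $\cO(F)$. A vertex of $G$ outside the median is outside two of $J, K, L$, so has a missing edge to the median by \eqref{outside}. The median is therefore a maximal clique, and so is a vertex of $\cT_t(F)$. In particular, if $K$ and $L$ are adjacent then $\mu(J, K, L) \in \{K, L\}$.

Fix a vertex $J$ and direct each edge $KL$ of $\cT_t(F)$ towards $\mu(J, K, L)$. If $K \to L$, then $L \setminus K \subset J$ and $J \cap K \subset L$, so $|J \cap L| > |J \cap K|$. Suppose there is a cycle in the undirected graph, and take $K$ on it with $|J \cap K|$ least. Then $K \to L$ and $K \to L'$ for some $L \ne L'$. The median $\mu(K, L, L')$ is in both $\{K, L\}$ and $\{K, L'\}$, so it equals $K$. That is,
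\[
L \cap L' \subset K \subset L \cup L'.
\]
Choose $w \in L \setminus K$ and $w' \in L' \setminus K$, which are necessarily distinct. As $K$ is a maximal clique, there are missing edges $wz$ and $w'z'$ with $z, z' \in K$. Here $z \in L' \setminus L$ and $z' \in L \setminus L'$, so the two missing edges are disjoint. However
\[
w, w' \in J, \qquad z, z' \in K, \qquad w, z' \in L, \qquad w', z \in L',
\]
so no missing edge joins them. This contradicts (A).
\end{proof}

\section{Proof of main result}\label{secproof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $\Delta = \Delta(G, a, s)$ and suppose $\cH_i(\Delta) \ne 0$. Then $\Delta$ has a face, so $|a| \ge s \ge 1$. We use induction on the number of vertices.

\medskip\noindent\emph{Case 1: all weights are positive.} We have $\Delta = \{F : \varphi(F) \le 2s - 1\}$. Filtering by the value of $\varphi$ shows that $\cH_i(\cL_t) \ne 0$ for some $t \le 2s - 1$. Give each edge of $\cT_t$ an arbitrary direction and consider the sequence
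\begin{equation}\label{resolution}
0 \longrightarrow \bigoplus_{KL \in E(\cT_t)} C(\cL(K) \cap \cL(L)) \longrightarrow \bigoplus_{K \in V(\cT_t)} C(\cL(K)) \longrightarrow C(\cL_t) \longrightarrow 0.
\end{equation}
Here $C(\cL(K))$ is the subcomplex of $C(\cL_t)$ spanned by the faces contained in $K$. The map to $C(\cL_t)$ is the sum of the inclusions. On the summand for an edge $KL$, the preceding map is the difference of the inclusions into $C(\cL(K))$ and $C(\cL(L))$. Both are chain maps.

As a sequence of vector spaces, \eqref{resolution} is a direct sum over the faces $F \in \cL_t$. The summand for $F$ is the augmented chain complex of the graph $\cT_t(F)$, which is exact by Lemma~\ref{tree}. So \eqref{resolution} is exact, and its long exact sequence leaves two possibilities.

The first is that $\cH_i(\cL(K)) \ne 0$ for some vertex $K$ of $\cT_t$. Then $|a| + i \le t \le 2s - 1$ by Lemma~\ref{piece}.

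The second is that $\cH_{i-1}(\cL(K) \cap \cL(L)) \ne 0$ for some edge $KL$. Take $F \in \cL(K) \cap \cL(L)$. As $K, L \in \cO(F)$, Lemma~\ref{uncross} gives $c(K \cap L) = t$, and so $\cL(K) \cap \cL(L) = \cL(K \cap L)$. Lemma~\ref{piece} now gives $|a| + i - 1 \le t$. But $\cT_t(F)$ has at least two vertices, so $t$ is even by Lemma~\ref{tree}. Hence $t \le 2s - 2$, and again $|a| + i \le 2s - 1$.

\medskip\noindent\emph{Case 2: some vertex $v$ of weight zero has a missing edge to a vertex of positive weight.} Let $p = a(M(\{v\})) \ge 1$. By \eqref{les}, either $\cH_i(\Delta - v) \ne 0$ or $\cH_{i-1}(\lk_\Delta \{v\}) \ne 0$.

Removing $v$ from a clique does not increase its cost, and a clique avoiding $v$ has the same cost in $G - v$ as in $G$. So $\Delta - v = \Delta(G - v, a|_{V \setminus \{v\}}, s)$, and in the first event we are done by induction. In the second, we apply induction to the complex in \eqref{link} with $B = \{v\}$, as we may since $|a| - p \ge s - p$. This gives
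\[
(|a| - p) + (i - 1) \le 2(s - p) - 1,
\]
so $|a| + i \le 2s - p \le 2s - 1$.

\medskip\noindent\emph{Case 3: neither of the above holds.} The vertices of weight zero and those of positive weight form two non-empty sets with no missing edge between them. By (A), one of these sets contains no missing edge, so some vertex $u$ is adjacent to all others. Adding $u$ to a clique does not increase its cost. Hence $\Delta$ is a cone with apex $u$, contradicting $\cH_i(\Delta) \ne 0$.
\end{proof}

\begin{remark}
Both assertions of Lemma~\ref{tree} are needed. Gluing the pieces $\cL(K)$ along trees raises the homological degree by at most one. This loss really occurs: take $G$ to be two non-adjacent vertices, each of weight one, and $t = 2$. It is harmless because it only happens for even $t$, while the top level $2s - 1$ is odd.
\end{remark}

\section{A doubly logarithmic bound for the first linear power}\label{secloglog}

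As in~\cite{DHS}, we bound $\rho(G)$ by passing repeatedly to neighbourhoods. The gain comes from using the following parameter in place of the number of vertices. Call a clique $Z$ \emph{forked} if $\Gamma(Z)$ contains an independent $3$-set, and say that two cliques \emph{clash} if their union is not a clique. Let $f(G)$ be the largest size of a family of pairwise clashing forked cliques.

Note that $f(G) \ge 1$ if and only if $\alpha(G) \ge 3$, and that $f$ does not increase on passing to an induced subgraph. If $Z$ is forked in $G_v$, then $Z \cup \{v\}$ is forked in $G$, and cliques through non-adjacent vertices clash. So
\begin{equation}\label{sum}
f(G) \ge \sum_{v \in A} f(G_v) \quad \text{for every independent set } A.
\end{equation}

\begin{lemma}\label{forked}
If $G$ has no induced $K_{2,2}$, then $f(G) \le \alpha(G)^{14}$.
\end{lemma}

\begin{proof}
We first recall Wagon's argument~\cite{Wagon} that $V$ can be partitioned into $k \le \binom{\alpha(G) + 1}{2} \le \alpha(G)^2$ cliques $V_1, \dotsc, V_k$. Take a largest independent set $A$. Each pair in $A$ has a clique as its common neighbourhood, by (B). Each $u \in A$ forms a clique together with the vertices whose only neighbour in $A$ is $u$, since $A$ is largest. These cliques cover $V$.

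Consider a family of at least two pairwise clashing forked cliques $Z_i$, none of which can be empty. Choose an independent $3$-set $\{p_i, q_i, r_i\} \subset \Gamma(Z_i)$ for each $i$. There are at most $k^3$ possibilities for the parts containing $p_i, q_i, r_i$. It suffices to show that each is taken by at most $k^4$ indices. So assume that all the $p_i$ lie in one part, all the $q_i$ in a second and all the $r_i$ in a third.

We claim that if $D$ is a set of indices such that $p_i q_j$ is a missing edge for all $i, j \in D$, then $|D| \le k^2$. Let $P$ be the clique $\{p_i : i \in D\}$, and call $(\Gamma(z) \cup \{z\}) \cap P$ the \emph{trace} of a vertex $z$. Adjacent vertices have nested traces, as otherwise they would form an induced $K_{2,2}$ with two vertices of $P$. So for each part $V_\ell$ we can choose $p^{(\ell)} \in P$ which lies in every non-empty trace of a vertex of $V_\ell$. Choose vertices $q^{(\ell)} \in \{q_i : i \in D\}$ in the same way.

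For $i \in D$, take a vertex of $Z_i$ with smallest trace, say in $V_\ell$. Its trace contains $p_i$ and hence $p^{(\ell)}$, so $Z_i \cup \{p^{(\ell)}\}$ is a clique. Similarly $Z_i \cup \{q^{(\ell')}\}$ is a clique for some $\ell'$. Thus $Z_i$ lies in the common neighbourhood of the missing edge $p^{(\ell)} q^{(\ell')}$. By (B), clashing cliques give different pairs $(\ell, \ell')$. This proves the claim, which holds equally with $r$ in place of $q$.

Write $i \prec j$ if $p_i$ is adjacent to $q_j$. In that case $p_i$ is a common neighbour of $p_j$ and $q_j$, while $q_j$ is a common neighbour of $p_i$ and $q_i$. So if $i \prec j \prec h$, then $p_i$ and $q_h$ are both common neighbours of $p_j$ and $q_j$, and $i \prec h$ by (B). Hence $\prec$ is a strict partial order. By the claim, its antichains have size at most $k^2$.

Suppose $i \prec j$ and take a missing edge $zz'$ with $z \in Z_i$ and $z' \in Z_j$. By (B), $Z_j \cup \{p_i\}$ and $Z_i \cup \{q_j\}$ are cliques. Therefore $p_i$ and $q_j$ lie in the clique $\Gamma(z) \cap \Gamma(z')$. If $p_i$ were adjacent to $r_j$, the same argument would put $r_j$ in this clique, although $q_j r_j$ is missing. If $p_j$ were adjacent to $r_i$, it would put $r_i$ in this clique, although $p_i r_i$ is missing. So the claim, with $r$ in place of $q$, shows that chains also have size at most $k^2$. By Dilworth's theorem there are at most $k^4$ indices.
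\end{proof}

\begin{proof}[Proof of Theorem~\ref{loglog}]
Suppose $\rho(G) \ge d \ge 1$ and let $G'$ be a minimal induced subgraph with $\rho(G') \ge d$. By Proposition~\ref{hochster} there is some $i \ge d$ with $\cH_i(X(G')) \ne 0$, while $\cH_i(X(G' - v)) = 0$ for every $v$. So \eqref{les} gives
\begin{equation}\label{critical}
\rho(G'_v) \ge d - 1 \quad \text{for every vertex $v$ of $G'$}.
\end{equation}

We first show that $d \ge 3$ forces $\alpha(G') \ge 3$, and hence $f(G) \ge 1$. Suppose not, and take a missing edge $uv$ of $G'$. The vertices of $G'_v$ adjacent to $u$ form a clique by (B), and the rest form a clique since $\alpha(G') \le 2$. Two cliques cannot cover an induced cycle of length at least five, so $G'_v$ is chordal. Then $\rho(G'_v) \le 1$ by Proposition~\ref{chordal}, contradicting \eqref{critical}.

Next we show by induction that, for $d \ge 4$,
\[
\rho(G) \ge d \quad \text{implies} \quad f(G) \ge b_d, \quad \text{where } b_d = 3^{(14/13)^{d-4}}.
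\]
For $d = 4$, \eqref{sum}, \eqref{critical} and the previous paragraph give $f(G') \ge \alpha(G') \ge 3$. For $d \ge 5$, Lemma~\ref{forked}, \eqref{sum} and \eqref{critical} give
\[
\alpha(G')^{14} \ge f(G') \ge \alpha(G') \, b_{d-1}.
\]
Hence $\alpha(G') \ge b_{d-1}^{1/13}$ and $f(G) \ge f(G') \ge b_{d-1}^{14/13} = b_d$.

We may assume that $\rho = \rho(G) \ge 4$. Then $b_\rho \le m^{14}$ by Lemma~\ref{forked}, so $(14/13)^{\rho - 4} \le 13 \log m$ and
\[
\rho \le 4 + \frac{\log 13 + \log\log m}{\log(14/13)} \le 14 \log\log m + 39.
\]
As $\reg I_G = \rho + 1$, this is the first statement. The second follows from Theorem~\ref{powers} on taking $m = n$.
\end{proof}

\end{document}
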